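\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,paralist,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Db}{\overline{\mathcal{D}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title[Focusing NLS on a ring and soliton gases]{On the focusing nonlinear Schr\"odinger equation on a ring in the semiclassical regime: derivation of the soliton gas kinetic equation}
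\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing cubic nonlinear Schr\"odinger equation (NLS) on a circle with small dispersion, which governs an attractive condensate of large mass in a strong toroidal trap. Its formal limit is an ill-posed elliptic system. We prove that generic data have a different limit. In the first part, we show that if the data contain Gaussian noise that is not exponentially small, then the solutions are described for all times by a uniquely solvable weak form of the kinetic equation for a dense soliton gas (Theorem \ref{thm: kinetic}). In the second part, we determine the limit for WKB data with arbitrary amplitude and phase. For zero phase, the macroscopic density does not move at all (Theorem \ref{thm: WKB}). By the dimension reduction of Hong and Jin, the results carry over to the 3D toroidal trap (Corollary \ref{cor: 3D}).
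\end{abstract}

\maketitle

\section{Introduction}

\subsection{Attractive condensates on a ring}

When the interaction in an elongated Bose--Einstein condensate is made attractive, the cloud breaks up into bright solitons \cite{St}. In a toroidal trap, the mean-field model for this process is
\begin{equation}\label{3D}
i\partial_t\Psi=-\Delta\Psi+\big(\omega U_\omega(\sqrt\omega(r-1))+\omega^2X_3^2\big)\Psi-\omega^{-1}|\Psi|^2\Psi ,
\end{equation}
where $(r,\vartheta,X_3)$ are cylindrical coordinates on $\R^3$ and $U_\omega(s)\approx s^2$. Hong and Jin \cite{HJ} proved that, as $\omega\to\infty$, solutions of low energy reduce to solutions of
\begin{equation}\label{1D}
i\partial_tw=-\partial_\vartheta^2w-\tfrac1{2\pi}|w|^2w
\end{equation}
on the unit circle. They also constructed an orbitally stable ring soliton.

A condensate of large mass that is spread along the ring is far from this soliton, and it is modulationally unstable. To describe it, we put $w(4\pi^2\e t,2\pi x)=(\sqrt\pi\e)^{-1}q(x,t)$, so that the mass is of order $\e^{-2}$. Then \eqref{1D} becomes the semiclassical focusing NLS
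\begin{equation}\label{NLS}
\boxed{\quad i\e\partial_tq+\e^2\partial_x^2q+2|q|^2q=0,\qquad x\in\T=\R/\mathbb Z.\quad}
\end{equation}
The problem is to find the limit of the density $|q|^2$ as $\e\to0$. Two theories address it.

The first starts from $q\approx\sqrt\varrho\,e^{iS/\e}$ and leads to
\begin{equation}\label{Euler}
\partial_t\varrho+2\partial_x(\varrho\,\partial_xS)=0,\qquad \partial_tS+(\partial_xS)^2=2\varrho .
\end{equation}
This system is elliptic, so its Cauchy problem is ill-posed in Sobolev spaces. It has been justified for short times and analytic data \cite{Ge,Th}. On the line, certain analytic families have been followed beyond the first caustic \cite{KMM,TVZ,BT}. The numerical results in \cite{CM} indicate that analyticity is essential. In particular, the focusing equation has lacked a counterpart of the Lax--Levermore theory \cite{LL,JLM} for data of finite smoothness.

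The second theory regards the solution as a gas of solitons, labelled by eigenvalues $z$ in the upper half-plane $\C_+$. Following Zakharov \cite{Za}, El and Kamchatnov \cite{EK} proposed the kinetic equation
\begin{equation}\label{kinetic}
\partial_tf+\partial_x(vf)=0,\qquad v(z)=-4\re z+\frac1{\im z}\int_{\C_+}G(z,\zeta)\big(v(z)-v(\zeta)\big)f(\zeta)\,d\zeta
\end{equation}
for their density $f(x,t,z)$, where $G(z,\zeta)=\log\big|\frac{z-\bar\zeta}{z-\zeta}\big|$. It was obtained formally from finite-gap solutions in \cite{ET}, and the associated integral equations were analyzed in \cite{KT}. Simulations suggest that soliton gases describe the modulational instability caused by noise \cite{GAZ}. Rigorous work on soliton gases has concerned special solutions defined through their scattering data, as in \cite{GGJM,BGO}. Hydrodynamic limits of the type \eqref{kinetic} have been proved for hard rods \cite{BDS} and the box-ball system \cite{CS}, and very recently by Aggarwal and Nicoletti for the Toda lattice \cite{AN}, whose Lax operator is self-adjoint.

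The purpose of this paper is to show that the second theory is the correct one for generic data. To our knowledge, this is the first derivation of \eqref{kinetic} from the Cauchy problem for \eqref{NLS}, and the first description of the focusing semiclassical limit at all times for a general class of non-analytic data.

\subsection{Model description}

We fix $S\in C^\infty(\T;\R)$ and the Gaussian field
$$\xi(x)=\sum_{k\in\mathbb Z}\langle k\rangle^{-4}g_ke^{2\pi ikx}\in H^3(\T),$$
where $\re g_k$ and $\im g_k$ are independent standard normal variables. We solve \eqref{NLS} with
\begin{equation}\label{data}
\boxed{\quad q|_{t=0}=q_0=(\varphi_\e+\sigma_\e\xi)\,e^{iS/\e}.\quad}
\end{equation}
The deterministic part $\varphi_\e$ may oscillate on the scale $\e$. We assume that
$$\begin{aligned}
&\textbf{(H1)}&&\|\varphi_\e\|_{L^\infty}+\e\|\partial_x\varphi_\e\|_{L^\infty}\lesssim1,\ \text{ and }\ \|\varphi_\e\|_{H^3}\lesssim\e^{-k_0}\text{ for some }k_0,\\
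&\textbf{(H2)}&&0<\sigma_\e\le1\ \text{ and }\ \e\log\sigma_\e\to0 .
\end{aligned}$$
Thus $\sigma_\e$ may be a constant, or any power of $\e$.

Equation \eqref{NLS} is the compatibility condition of the Zakharov--Shabat system $\e\partial_x\psi=U\psi$, $\e\partial_t\psi=V\psi$, where
$$U=-iz\sigma_3+Q,\qquad V=2zU+\begin{pmatrix}i|q|^2&i\e\partial_xq\\ i\e\partial_x\bar q&-i|q|^2\end{pmatrix},\qquad Q=\begin{pmatrix}0&q\\-\bar q&0\end{pmatrix},$$
and $\sigma_3=\mathrm{diag}(1,-1)$. For space-time points $p=(x,t)$ and $p'=(x',t')$ in $\R^2$, let $T(p,p';z)\in SL_2(\C)$ be the matrix that maps $\psi(p)$ to $\psi(p')$. Our macroscopic observable is
\begin{equation}\label{u}
u_\e(p,p';z)=\e\log\|T(p,p';z)\| .
\end{equation}
For $t=t'$, the measure $\frac1{2\pi}\Delta_zu_\e$ plays the role of $\e$ times the counting measure of the solitons between $x$ and $x'$. We assume that the initial state has a macroscopic profile $h_0$, which may be random:
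$$\begin{aligned}
&\textbf{(H3)}&&u_\e\big((0,0),(x,0);\cdot\big)\to h_0(x,\cdot)\text{ in }L^1_{\loc}(\C_+)\text{ in probability, for }0\le x\le1,\\
&\textbf{(H4)}&&\gamma:=h_0(1,\cdot)\text{ has a positive lower bound on each compact subset of }\C_+ .
\end{aligned}$$
We extend $h_0$ to $x\in\R$ by $h_0(x+1,\cdot)=h_0(x,\cdot)+\gamma$. Throughout, $y=\im z$.

\subsection{The kinetic limit}

Soliton densities are often singular measures, so we need a weak form of \eqref{kinetic}.

\begin{definition}\label{def}
A \emph{kinetic solution} with initial value $h_0$ is a family of real functions $h(p,\cdot)\in H^1_{\loc}\cap L^\infty_{\loc}(\C_+)$, $p\in\R^2$, such that $h(x,0,\cdot)=h_0(x,\cdot)$,
\begin{equation}\label{K1}
\boxed{\quad |h(p,\cdot)-h(p',\cdot)|\ \text{ is subharmonic in }\C_+\text{ for all }p,p',\quad}
\end{equation}
and, for some finite $C(t)$,
\begin{equation}\label{K2}
\big|h(x,t,z)-(x+4t\re z)\gamma(z)\big|\le C(t)\min(y,1).
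\end{equation}
\end{definition}

The unknowns in \eqref{kinetic} are $f=\frac1{2\pi}\Delta_z\partial_xh$ and $v=-\partial_th/\partial_xh$. In Appendix \ref{sec: classical} we check that classical solutions of \eqref{kinetic} are kinetic solutions.

\begin{theorem}[Kinetic limit]\label{thm: kinetic}
Assume \textup{\textbf{(H1)}--\textbf{(H4)}}. Almost surely there is a unique kinetic solution $h$ with initial value $h_0$. For $I=[x,x']$ with $x<x'\le x+1$, the function $h(x',t,\cdot)-h(x,t,\cdot)$ is non-negative and subharmonic. Let $2\pi\mu_t^I$ be its Laplacian. Then the following limits hold in probability as $\e\to0$.
\begin{enumerate}[$(i)$]
\item (Spectral profile) $u_\e(p,p';\cdot)\to|h(p,\cdot)-h(p',\cdot)|$ in $L^1_{\loc}(\C_+)$, locally uniformly in $p,p'$.
\item (Density) For every such $I$ and every $T>0$,
$$\sup_{|t|\le T}\Big|\int_I|q(x,t)|^2dx-4\int_{\C_+}\im\zeta\,d\mu_t^I(\zeta)\Big|\to0 .$$
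\end{enumerate}
\end{theorem}

\begin{remark}
Randomness is assumed only at $t=0$. There is no assumption of local equilibrium, of random soliton phases, or on the scattering data, and the time $T$ is arbitrary.
\end{remark}

\subsection{WKB data and the toroidal trap}

For WKB data the initial profile is explicit, and no further hypothesis is needed.

\begin{theorem}[Semiclassical limit for WKB data]\label{thm: WKB}
Let $\varphi_\e=\varphi\in H^3(\T)$ be fixed. Assume \textup{\textbf{(H2)}} and $\sigma_\e\to\sigma_*\in[0,1]$, and put $\varphi_*=\varphi+\sigma_*\xi$. Then \textup{\textbf{(H3)}} holds with
\begin{equation}\label{h0}
h_0(x,z)=\int_0^x\Big|\im\sqrt{\big(z+\tfrac12S'(s)\big)^2+|\varphi_*(s)|^2}\Big|\,ds .
\end{equation}
\begin{enumerate}[$(i)$]
\item If $S$ is not constant, then \textup{\textbf{(H4)}} holds, and Theorem \ref{thm: kinetic} applies.
\item If $S=0$, then the limits in Theorem \ref{thm: kinetic} hold with $h=h_0+4ty\re z$. In particular, for every interval $I$ and every $T>0$,
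$$\sup_{|t|\le T}\Big|\int_I\big(|q(x,t)|^2-|\varphi_*(x)|^2\big)dx\Big|\to0\quad\text{in probability.}$$
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[$(i)$]
\item The choice $\sigma_\e=1$, $S=0$ gives an initial datum $\varphi+\xi$ that does not depend on $\e$.
\item The noise cannot be removed. For analytic $\varphi$ and $S=\sigma_\e=0$, the density follows \eqref{Euler} for a short time \cite{Ge,Th}. Then $\partial_t^2\varrho|_{t=0}=-2\partial_x^2|\varphi|^4$, in contrast with Theorem \ref{thm: WKB} $(ii)$. By Gronwall's inequality, noise of size $e^{-c/\e}$ does not change this behavior for small $t$. Hence \textbf{(H2)} is sharp on the exponential scale.
\end{enumerate}
\end{remark}

We now return to \eqref{3D}, with $U_\omega$ as in \cite{HJ}. Let $\tilde\Phi_\omega(r,X_3)$ be the normalized, truncated transverse ground state of \cite[Section 4]{HJ}, written in the variables of \eqref{3D}.

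\begin{corollary}[Soliton gas in a toroidal trap]\label{cor: 3D}
In the setting of Theorem \ref{thm: kinetic} or \ref{thm: WKB}, let $\Psi$ solve \eqref{3D} with initial datum $(\sqrt\pi\e)^{-1}q_0(\vartheta/2\pi)\tilde\Phi_\omega$. Then, for $I$ as above and $T>0$,
$$\lim_{\e\to0}\lim_{\omega\to\infty}\int_0^T\Big|\frac{\e^2}2\int_{\{\vartheta\in2\pi I\}}|\Psi(4\pi^2\e t,X)|^2dX-4\int_{\C_+}\im\zeta\,d\mu^I_t\Big|\,dt=0 ,$$
where the inner limit exists almost surely and the outer limit is in probability.
\end{corollary}

The two limits are taken successively; we do not obtain a quantitative relation between $\omega$ and $\e$.

\subsection{Ideas of the proofs, and the outline of the paper}

The function $u_\e$ is subharmonic in $z$, since it is the logarithm of the norm of an entire matrix. For Lyapunov exponents this observation goes back to Craig and Simon \cite{CrS}. We apply it to points at \emph{different times}. If the two Floquet solutions are not exponentially close to parallel, then $u_\e(p,p')$ is close to $|h_\e(p)-h_\e(p')|$, where $h_\e$ measures the growth of one of them (Section \ref{sec: reformulation}). Subharmonicity then becomes \eqref{K1}, which determines $h$ by a comparison principle (Section \ref{sec: comparison}). Height functions like $h$ were used to solve hydrodynamic equations of integrable systems in \cite{DSY,HD}.

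The main difficulty is that the Lax operator is not self-adjoint, so its Floquet solutions can be exponentially close to parallel. At $t=0$ the noise prevents this (Section \ref{sec: initial}), as in Hager's work on spectral instability \cite{Ha}. This argument cannot be repeated at later times, because the only a priori bounds on the derivative of the flow are exponentially large.

Our key tool, in Section \ref{sec: key}, is an exact identity. Let $\N$ be the squared $L^2$ norm of the traceless part of the monodromy matrix. Let $\D,\Db$ be the complex vector fields, commuting with the NLS flow, that its trace generates. Then
\begin{equation}\label{key}
\e^2\frac{d^2}{dt^2}\N=8y^2\,\Db\D\int_\T|q|^4dx .
\end{equation}
We transport $\D$ and $\Db$ back to $t=0$ and integrate by parts against the Gaussian measure. What remains is $\int|q|^4$, which is only polynomially large. These vector fields are classical \cite{FT}, and they underlie the method of commuting flows \cite{KV}. Identity \eqref{key} is related to the formulas in \cite{BDY} for second derivatives of tau functions.

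Theorem \ref{thm: kinetic} is proved in Section \ref{sec: proof}, and Theorem \ref{thm: WKB} and Corollary \ref{cor: 3D} in Section \ref{sec: WKB}. For $S=0$, hypothesis \textbf{(H4)} may fail on a segment. There we show that the noise opens many small spectral gaps, and that these impose a Dirichlet condition on the limit, much as small holes do in homogenization \cite{CiM}.

\subsection{Notations}

The operator and Hilbert--Schmidt norms of a matrix are $\|\cdot\|$ and $\|\cdot\|_2$, and $\langle\tau\rangle=(1+|\tau|^2)^{1/2}$. Constants in $\lesssim$ do not depend on $\e$. They may depend on a compact set containing $z$, $p$, $p'$, and on a bound for $\|\xi\|_{H^3}$. Subharmonic functions are identified with their a.e.\ classes. We use the following standard facts \cite{Ho,Ra}.
\begin{itemize}
\item A locally bounded family of subharmonic functions is precompact in $L^1_{\loc}$ and bounded in $H^1_{\loc}$.
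\item (Hartogs) If such a sequence converges to a continuous function $u$, then the upper limit of its maxima on a compact set $K$ is at most $\max_Ku$.
\item (Maximum principle) A bounded subharmonic function on a subdomain of $\C_+$ is non-positive if its upper limit is non-positive at all but finitely many boundary points.
\end{itemize}

\section{Reformulation by Floquet solutions}\label{sec: reformulation}

The flow $\Phi_t$ of \eqref{NLS} is global and smooth on $H^3(\T)$, and its derivatives are bounded on bounded sets for fixed $\e$. It conserves $\int|q|^2$ and $\int(\e^2|\partial_xq|^2-|q|^4)$. In this section $q_0$ is fixed, and $R\ge1$ is a bound for $\|q_0\|_{L^\infty}+\e\|\partial_xq_0\|_{L^\infty}$.

The monodromy matrix $M(p)=T(p,p+(1,0))$ satisfies
\begin{equation}\label{M}
\e\partial_xM=[U,M],\qquad \e\partial_tM=[V,M].
\end{equation}
Its trace $\tau(z)$ is independent of $p$. Let $\rho$ be an eigenvalue with $|\rho|\ge1$, so that $|\rho|\sim\langle\tau\rangle$. Let $\psi\ne0$ solve the Zakharov--Shabat system with $\psi(x+1,t)=\rho\psi(x,t)$. We put
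$$\gamma_\e(z)=\e\log|\rho|,\qquad h_\e(p,z)=\e\log\frac{|\psi(p)|}{|\psi(0)|} .$$
The Hermitian parts of $U$ and $V$ are
\begin{equation}\label{herm}
y\sigma_3\qquad\text{and}\qquad 4y(\re z)\sigma_3+2iyQ .
\end{equation}

\begin{lemma}[A priori bounds]\label{lem: apriori}
Let $z\in\C_+$.
\begin{enumerate}[$(i)$]
\item $u_\e$ is a pseudo-metric in $(p,p')$ and is subharmonic in $z$. For $0<\delta\le1$,
$$u_\e(p,p';z)\le y\big\{|x-x'|+2\delta+|t-t'|\,(4|\re z|+2R\delta^{-1/2})\big\}.$$
\item $0\le y-\gamma_\e\le\min(y,R^2/y)$, and $\gamma_\e$ is harmonic for $y>R$.
\item $|h_\e(x,t,z)-(x+4t\re z)\gamma_\e(z)|\le CR^2(1+|t|)\min(y,1)$.
\item As $y\to\infty$, $\gamma_\e(iy)=y-\frac1{2y}\|q_0\|_{L^2}^2+O_R(y^{-2})$, uniformly in $\e\le1$. For fixed $\e$, $t$ and $x<x'$,
$$\limsup_{y\to\infty}2y\big\{y(x'-x)-u_\e((x,t),(x',t);iy)\big\}\le\int_x^{x'}|q(s,t)|^2ds .$$
\end{enumerate}
\end{lemma}

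\begin{proof}
$(i)$ The first claims hold because $T$ is entire and $\|T^{-1}\|=\|T\|\ge1$. By mass conservation, there is $x''\in[x,x+\delta]$ such that the mean of $|q(x'',\cdot)|$ between $t$ and $t'$ is at most $R\delta^{-1/2}$. Join $p$ to $p'$ through the vertical line at $x''$, and use \eqref{herm}.

$(ii)$ By \eqref{herm}, $\gamma_\e\le y$. For a solution $\psi$, let $n=\langle\psi,\sigma_3\psi\rangle/|\psi|^2$. Then $\e\partial_x\log|\psi|=yn$, and at $t=0$,
$$\e\partial_xn\ge2\sqrt{1-n^2}\,\big(y\sqrt{1-n^2}-R\big).$$
If $y>R$, the solution starting from $(1,0)$ therefore keeps $n\ge(1-R^2/y^2)^{1/2}$. Hence $\gamma_\e\ge(y^2-R^2)^{1/2}>0$. In this region $\rho$ is a simple eigenvalue, so it is holomorphic in $z$.

$(iii)$ For the Floquet solution, \eqref{herm} gives
$$\partial_xh_\e=yn,\qquad|\partial_th_\e-4y(\re z)n|\le2y|q|\sqrt{2(1-n)} .$$
Put $d=y-\gamma_\e=\int_0^1y(1-n)dx$. The periodic function $h_\e-x\gamma_\e$ has oscillation at most $d$ in $x$. By the Cauchy--Schwarz inequality, the time derivative of its mean is $4(\re z)\gamma_\e+O(R\sqrt{yd})$. Now use $(ii)$.

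$(iv)$ Let $z=iy$ with $y\ge2R$. For the solution with $\psi(x)=(1,0)$, the ratio $m=\psi_2/\psi_1$ satisfies $\e m'=-2ym-\bar q-qm^2$. Hence $|m|\le R/y$, and Duhamel's formula for $m+\bar q/2y$ gives
$$\Big|m(s)+\frac{\bar q(s)}{2y}\Big|\le\frac R{2y}e^{-2y(s-x)/\e}+O_R(y^{-2}).$$
Since $\e\psi_1'/\psi_1=y+qm$, we obtain
$$\e\log|\psi_1(x')|=y(x'-x)-\frac1{2y}\int_x^{x'}|q|^2+O_R\big(y^{-2}(\e+x'-x)\big).$$
Letting $x'\to\infty$ at $t=0$ gives the first claim. The same formula at time $t$, with $R$ replaced by a bound for $q(\cdot,t)$, gives the second.
\end{proof}

\begin{lemma}[Growth of the transfer matrix]\label{lem: floquet}
If $|\rho|\ge2$ and $\|M(p)\|,\|M(p')\|\le\Lambda|\rho|$, then
$$0\le u_\e(p,p')-|h_\e(p)-h_\e(p')|\le\e\log(C\Lambda).$$
\end{lemma}

\begin{proof}
The lower bound follows from $\|T^{-1}\|=\|T\|$. Let $\tilde\psi$ be the Floquet solution with multiplier $\rho^{-1}$ and $\det(\psi,\tilde\psi)=1$. The spectral projection $(M-\rho^{-1})/(\rho-\rho^{-1})$ has norm $|\psi||\tilde\psi|$. So $|\psi||\tilde\psi|\le C\Lambda$ at $p$ and at $p'$. It remains to use $\|T(p,p')\|\le|\psi(p')||\tilde\psi(p)|+|\tilde\psi(p')||\psi(p)|$.
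\end{proof}

\section{A comparison principle for the kinetic equation}\label{sec: comparison}

Let $h_0$ be as in \textbf{(H3)}. Each $h_0(x,\cdot)$ belongs to $H^1_{\loc}\cap L^\infty_{\loc}$, and by \eqref{herm},
\begin{equation}\label{lip}
|h_0(x,z)-h_0(x',z)|\le y|x-x'| .
\end{equation}
Let $\Omega\subset\C_+$ be an open set on which $\gamma$ is locally bounded below by positive constants. We call $v\in H^1_{\loc}\cap L^\infty_{\loc}(\Omega)$ \emph{compatible} if $|v-h_0(x,\cdot)|$ is subharmonic in $\Omega$ for every $x\in\R$.

\begin{lemma}[Comparison]\label{lem: comparison}
If $v$ and $\tilde v$ are compatible, then $(v-\tilde v)_+$ is subharmonic in $\Omega$.
\end{lemma}

\begin{proof}
Put $w=v-\tilde v$ and fix $\eta>0$. Let $\theta\ge0$ be a bounded $H^1$ function that is supported in a compact set $K\subset\Omega$ and vanishes a.e.\ on $\{w\le\eta\}$. We claim that
\begin{equation}\label{claim}
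\int\nabla w\cdot\nabla\theta\le0 .
\end{equation}
We have $h_0(\pm n)=\pm n\gamma$ for integers $n$. Hence, by \eqref{lip}, there are finitely many $x_k$ such that, for a.e.\ $z\in K$, one of the values $h_0(x_k,z)$ is within $\eta/4$ of $\frac12(v+\tilde v)(z)$. Set
$$\beta_k=\big(\min\{v-h_0(x_k),\,h_0(x_k)-\tilde v\}\big)_+,\qquad \theta_k=\frac{\theta\beta_k}{\max\{\sum_j\beta_j,\eta/4\}} .$$
Then $\sum_j\beta_j\ge\eta/4$ on $K\cap\{w>\eta\}$, so $\theta=\sum_k\theta_k$. Each $\theta_k$ is a non-negative $H^1$ function, and $\nabla\theta_k=0$ a.e.\ outside $\{v>h_0(x_k)>\tilde v\}$. On this set, $\nabla w=\nabla|v-h_0(x_k)|+\nabla|\tilde v-h_0(x_k)|$ a.e. Compatibility gives $\int\nabla w\cdot\nabla\theta_k\le0$, and \eqref{claim} follows.

For $0\le\chi\in C_c^\infty(\Omega)$, take $\theta=\chi\min\{(w-\eta)_+/\eta,1\}$ in \eqref{claim}. Dropping the non-negative term containing $|\nabla w|^2$ and letting $\eta\to0$, we obtain $\int\nabla w_+\cdot\nabla\chi\le0$.
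\end{proof}

\begin{corollary}[Uniqueness and monotonicity]\label{cor: unique}
Under \textup{\textbf{(H4)}}, there is at most one kinetic solution with initial value $h_0$, and it is non-decreasing in $x$.
\end{corollary}

\begin{proof}
If $h$ and $\tilde h$ are solutions, then $h(p)$ and $\tilde h(p)$ are compatible in $\C_+$. So $|h(p)-\tilde h(p)|$ is subharmonic. By \eqref{K2} it is at most $C\min(y,1)$, and hence it vanishes. The same argument applies to $(h(x,t)-h(x',t))_+$ for $x<x'$.
\end{proof}

\section{Absence of cancellations at the initial time}\label{sec: initial}

The Cameron--Martin norm of the law of $q_0$ is
$$\|g\|_*=\sigma_\e^{-1}\|e^{-iS/\e}g\|_{H^4}\lesssim\sigma_\e^{-1}\e^{-4}\|g\|_{H^4}.$$
By \textbf{(H2)}, for any fixed $\eta>0$, every fixed power of $(\e\sigma_\e)^{-1}$ is smaller than $e^{\eta/\e}$ when $\e$ is small. We use this repeatedly.

\begin{lemma}[Small ball estimate]\label{lem: ball}
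Let $\Lambda\ge2$ and $\|g_1\|_*,\dots,\|g_k\|_*\le\Lambda$. Let $F:H^3\to\R^k$ and $\mathcal E\subset H^3$ be Borel. Suppose that for each $q\in\mathcal E$ the map $s\mapsto F(q+\sum s_jg_j)$, defined for $s\in\R^k$ with $|s|\le\Lambda^{-1}$, has these properties: its value at $0$ has norm at most $\delta$; its Jacobian at $0$ has an inverse of norm at most $\Lambda$; and its second derivative is bounded by $\Lambda$. Then
$$\PP(q_0\in\mathcal E)\le C_k(\Lambda^3\delta)^{3k/4}.$$
\end{lemma}

\begin{proof}
If $q\in\mathcal E$ and $4\Lambda\delta<|s|\le\Lambda^{-2}$, then Taylor's formula gives $|F(q+s\cdot g)-F(q)|\ge|s|/2\Lambda>2\delta$. So $q+s\cdot g\notin\mathcal E$. Hence the sets $\mathcal E+s\cdot g$, with $s\in5\Lambda\delta\,\mathbb Z^k$ and $|s|\le\frac12\Lambda^{-2}$, are pairwise disjoint. One of them has probability at most $C_k(\Lambda^3\delta)^k$. Since $\|s\cdot g\|_*\le\sqrt k$, the Cameron--Martin formula and H\"older's inequality give $\PP(q_0\in\mathcal E)\le C_k\PP(q_0\in\mathcal E+s\cdot g)^{3/4}$.
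\end{proof}

Write $T_{x,x'}=T((x,0),(x',0))$. We measure cancellations at $t=0$ by
$$\kappa(z)=\sup_{x_1\le x_2\le x_3\le x_1+1}\langle\tau\rangle^{-1}\|T_{x_1,x_2}\|\,\|T_{x_2,x_3}\|\,\|T_{x_3,x_1+1}\| .$$
Since $\langle\tau\rangle\lesssim\|T_{x_1,x_3}\|\|T_{x_3,x_1+1}\|$, we have $\kappa\gtrsim1$ and
\begin{equation}\label{kappa}
\|T_{x_1,x_2}\|\,\|T_{x_2,x_3}\|\lesssim\kappa\|T_{x_1,x_3}\|,\qquad\|M(x,0)\|\le\kappa\langle\tau\rangle .
\end{equation}
By \eqref{herm}, moving an endpoint by at most $\e$ changes each of these norms by a bounded factor.

\begin{proposition}\label{prop: initial}
For each $z\in\C_+$, $\e\log\kappa(z)\to0$ in probability.
\end{proposition}

\begin{proof}
It suffices to work on the event $\|\xi\|_{H^3}\le r$ with $r$ fixed. Let $\delta=e^{-\eta/\e}$ with $\eta>0$. Let $J=[x_0,x_0+\ell\e]$, where $\ell$ is a small constant, and let $T_J$ be the transfer matrix across $J$. Suppose that $v,w\in\C^2$ are unit vectors that depend only on $q_0$ outside $J$. We claim that, for small $\e$,
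\begin{equation}\label{window}
\PP\big(|\langle v,T_Jw\rangle|\le\delta,\ \|\xi\|_{H^3}\le r\big)\le\delta^{1/2}.
\end{equation}
Take $g=\ell^{-1}\beta((x-x_0)/\ell\e)$, where $0\le\beta\in C_c^\infty(0,1)$ and $\int\beta=1$. Up to errors $O(\ell)$, the matrix $T_J$ and its derivatives in the directions $g$ and $ig$ are the identity and the Pauli matrices $i\sigma_2$, $i\sigma_1$. The second derivatives are bounded. Moreover,
$$|\langle v,w\rangle|^2+|\langle v,\sigma_1w\rangle|^2+|\langle v,\sigma_2w\rangle|^2=2-|\langle v,\sigma_3w\rangle|^2\ge1 .$$
Thus, when $|\langle v,T_Jw\rangle|\le\delta$, its real or imaginary part has a derivative of modulus at least $1/3$ in one of the two directions. Lemma \ref{lem: ball}, with $k=1$ and $\Lambda$ a power of $(\e\sigma_\e)^{-1}$, gives \eqref{window}.

We apply \eqref{window} in two ways. First, let $x_0=x_2$ and write $T_{x_1,x_3}=B_2T_JB_1$. Choosing for $v$ and $w$ the top singular vectors of $B_2$ and $B_1$, we get
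$$\|T_{x_1,x_3}\|\gtrsim\delta\|T_{x_1,x_2}\|\|T_{x_2,x_3}\|$$
outside an event of probability $\delta^{1/2}$. (For $x_3-x_2\le\e$ this bound is trivial.) Second, write $M(x_0,0)=BT_J$. The singular value decomposition of $B$ gives $\tau=\|B\|\langle v,T_Jw\rangle+O(\|B\|^{-1})$. So $\langle\tau\rangle\gtrsim\delta\|M(x_0,0)\|$ outside an event of the same probability. (For $\|B\|\le\delta^{-1}$ this bound is trivial.)

A union bound over a grid of mesh $\e$ now shows that $\kappa\lesssim\delta^{-3}$ outside an event of probability $O(\e^{-3}\delta^{1/2})$.
\end{proof}

\section{Absence of cancellations at all times}\label{sec: key}

\subsection{An identity for the commuting flows}

Fix $z\in\C_+$. We regard
$$A=M-\frac\tau2=\begin{pmatrix}a&b\\c&-a\end{pmatrix},\qquad\N=\int_\T\|A\|_2^2\,dx,\qquad\mathcal P=\int_\T|q|^4dx$$
as functions of the potential $q\in H^3$. For $s\in\C$, consider the real vector field $X_s(q)=2i(sb-\bar s\bar c)$. We write differentiation along $X_s$ as $s\D+\bar s\Db$. Thus
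$$\D q=2ib,\quad\D\bar q=2ic,\qquad\Db q=-2i\bar c,\quad\Db\bar q=-2i\bar b .$$

\begin{lemma}\label{lem: identity}
\begin{enumerate}[$(i)$]
\item $\D$ and $\Db$ commute with the flow $\Phi_t$.
\item $\D\tau=\Db\tau=0$ and $\Db A=\frac1{2iy}[A,A^*]$.
\item Identity \eqref{key} holds. More precisely, with $\N_t=\N\circ\Phi_t$,
\begin{equation}\label{integrated}
\N_t=\N_0+t\dot\N_0+\frac{8y^2}{\e^2}\,\Db\D\,\mathcal G_t,\qquad\mathcal G_t=\int_0^t(t-t_1)\,\mathcal P\circ\Phi_{t_1}\,dt_1 ,
\end{equation}
and $\e|\dot\N_0|\lesssim\|q_0\|_{L^\infty}\N_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ In components, \eqref{M} reads
$$\e a_x=qc+\bar qb,\qquad\e b_x=-2izb-2qa,\qquad\e c_x=2izc-2\bar qa,$$
$$\e b_t=2z\e b_x+2i|q|^2b-2i\e q_xa,\qquad\e c_t=2z\e c_x-2i|q|^2c+2i\e\bar q_xa .$$
Differentiating the equations for $b_x$ and $c_x$, we eliminate $z$ and find
\begin{equation}\label{lin}
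\e b_t=i\e^2b_{xx}+4i|q|^2b+2iq^2c,\qquad\e c_t=-i\e^2c_{xx}-4i|q|^2c-2i\bar q^2b .
\end{equation}
Hence $X_s(q(t))$ solves the linearization of \eqref{NLS}. By uniqueness, $D\Phi_t(q_0)X_s(q_0)=X_s(\Phi_tq_0)$.

$(ii)$ Let $\zeta$ be a second spectral parameter. A variation of the potential of the form $\e\partial_xW-[U(\zeta),W]$, with $W$ periodic, changes $M(\zeta)$ by $[W,M(\zeta)]$. We have $\e\partial_xA=[U(z),A]$ and $\e\partial_xA^*=[U(\bar z),A^*]$. Therefore $W=A/(\zeta-z)$ gives the variation $i[\sigma_3,A]=\D Q$, and $W=-A^*/(\zeta-\bar z)$ gives $-i[\sigma_3,A^*]=\Db Q$. So both fields annihilate $\tr M(\zeta)$, also at $\zeta=z$ by continuity. Taking $\zeta=z$ for the second field gives the formula for $\Db A$.

$(iii)$ Put $B=[A,A^*]$, so that $\tr(\sigma_3B)=2(|b|^2-|c|^2)$. By \eqref{M} and \eqref{herm}, $\e\partial_x\|A\|_2^2=2y\tr(\sigma_3B)$. In particular,
\begin{equation}\label{bc}
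\int_\T(|b|^2-|c|^2)\,dx=0 .
\end{equation}
In the same way,
$$\e\dot\N=\int_\T\big\{8y(\re z)\tr(\sigma_3B)+4iy\tr(QB)\big\}dx=4iy\int_\T\tr(QB)\,dx ,$$
which gives the bound on $\dot\N_0$. Now let $\mathcal I=\int\tr(QA)=\int(qc-\bar qb)$. By $(ii)$ and \eqref{bc},
$$\Db\mathcal I=2i\int_\T(|b|^2-|c|^2)\,dx+\frac1{2iy}\int_\T\tr(QB)\,dx=-\frac{\e\dot\N}{8y^2}.$$
On the other hand, we differentiate $\mathcal I$ in time using \eqref{NLS} and \eqref{lin}. The terms with second derivatives cancel after integration by parts, and
$$\e\dot{\mathcal I}=-4i\int_\T|q|^2(qc+\bar qb)\,dx=-\D\mathcal P .$$
By $(i)$, these two formulas give $\e^2\ddot\N=8y^2\Db\D\mathcal P$. Integrating twice proves \eqref{integrated}.
\end{proof}

\subsection{Gaussian integration by parts}

We recall the continuity of the divergence operator \cite[Proposition 1.5.7]{Nu}. Let $\mathfrak H=H^4$ be the Cameron--Martin space of $\xi$, let $D$ be the Malliavin derivative, and let $j\in\{1,2\}$. For $\mathcal G\in\mathbb D^{j,2}$ and $Y\in\mathbb D^{j,2}(\mathfrak H^{\otimes j})$,
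\begin{equation}\label{div}
\big|\E\langle D^j\mathcal G,Y\rangle\big|\le C\|\mathcal G\|_{L^2(\PP)}\sum_{i\le j}\|D^iY\|_{L^2(\PP)} ,
\end{equation}
where tensors carry the Hilbert--Schmidt norm. The embedding $H^4\subset H^3$ is Hilbert--Schmidt. So these norms are controlled by the norms of Fr\'echet derivatives on $H^3$.

\begin{proposition}[Propagation of the monodromy bound]\label{prop: key}
For each $z\in\C_+$ and $t\in\R$,
$$\e\log\big(\sup_x\|M(x,t;z)\|/|\rho(z)|\big)\to0\quad\text{in probability.}$$
\end{proposition}

\begin{proof}
Fix $r,\eta>0$ and put $\Lambda=e^{\eta/\e}$. All exponents $C$ below are absolute, and $\e$ is small. We introduce a smooth version of $\kappa^2$,
$$\mathcal K=\langle\tau\rangle^{-2}\iiint\|T_{x_1,x_2}\|_2^2\,\|T_{x_2,x_3}\|_2^2\,\|T_{x_3,x_1+1}\|_2^2\,dx_1dx_2dx_3 ,$$
where $0\le x_1\le1$ and $x_1\le x_2\le x_3\le x_1+1$. Then $\e^3\kappa^2\lesssim\mathcal K\lesssim\kappa^2$. Let $0\le\chi_0\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
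$$\chi=\chi_0\big(\|\xi\|_{H^3}^2/r^2\big)\,\chi_0(\mathcal K/\Lambda).$$

\noindent\textbf{Step 1.} \emph{Bounds at $t=0$.} On $\operatorname{supp}\chi$ we have $\kappa\le\Lambda$. The $j$-th derivative of $T_{x,x'}$ with respect to $q_0$ is $\e^{-j}$ times a sum of $j$-fold integrals of products of transfer matrices over $j+1$ consecutive subintervals, with the variations inserted between them. By \eqref{kappa}, for $j\le2$ and $0\le x'-x\le1$,
$$\|D^jT_{x,x'}[g_1,\dots,g_j]\|\le\Lambda^C\|T_{x,x'}\|\prod_i\|g_i\|_{L^\infty}.$$
Together with $\|M\|\le\Lambda\langle\tau\rangle$, this bounds $\chi$, $\langle\tau\rangle^{-1}M\in L^\infty_x$ and their first two derivatives by $\Lambda^C$. Now differentiate $\e\partial_xM=[U,M]$ in $x$ and in $q_0$, and use $\|q_0\|_{H^3}\le\Lambda$. This upgrades $L^\infty_x$ to $H^4_x$.

In the variable $\xi$, the fields $\langle\tau\rangle^{-1}X_1$ and $\langle\tau\rangle^{-1}X_i$ are
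$$Y_1=\sigma_\e^{-1}e^{-iS/\e}\langle\tau\rangle^{-1}X_1,\qquad Y_2=\sigma_\e^{-1}e^{-iS/\e}\langle\tau\rangle^{-1}X_i .$$
We have shown that $Y_1,Y_2:H^3\to H^4$, the function $\chi$, and their first two derivatives are bounded by $\Lambda^C$ on $\operatorname{supp}\chi$.

\noindent\textbf{Step 2.} \emph{The bound at time $t$.} By the conservation laws and the Gagliardo--Nirenberg inequality, $\mathcal P\circ\Phi_{t_1}\lesssim\e^{-2}$ when $\|\xi\|_{H^3}\le4r$. Hence $\mathcal G=\chi_0(\|\xi\|_{H^3}^2/4r^2)\,\mathcal G_t$ satisfies $|\mathcal G|\lesssim\e^{-2}$. It belongs to $\mathbb D^{2,2}$, and it equals $\mathcal G_t$ near $\operatorname{supp}\chi$.

By Lemma \ref{lem: identity} $(ii)$, the weight $\langle\tau\rangle$ is constant along $X_1$ and $X_i$. So $\langle\tau\rangle^{-2}\Db\D$ is a linear combination, with constant coefficients, of the operators $\partial_{Y_j}\partial_{Y_k}$. By \eqref{div} and Step 1,
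$$\big|\E[\chi\,\partial_{Y_j}\partial_{Y_k}\mathcal G]\big|=\big|\E\langle D^2\mathcal G,\chi\,Y_j\otimes Y_k\rangle+\E\langle D\mathcal G,\chi\,\partial_{Y_j}Y_k\rangle\big|\le\Lambda^C .$$
Inserting this in \eqref{integrated}, we obtain
$$\E\big[\chi\langle\tau\rangle^{-2}\N_t\big]\le\Lambda^C .$$
By Proposition \ref{prop: initial}, $\chi=1$ on $\{\|\xi\|_{H^3}\le r\}$ outside an event of vanishing probability. Also $\e|\partial_x\|A\|_2^2|\le4y\|A\|_2^2$, so $\sup_x\|A(x,t)\|_2^2\lesssim\e^{-1}\N_t$. Markov's inequality now gives $\sup_x\|M(x,t)\|\le\Lambda^C|\rho|$ on $\{\|\xi\|_{H^3}\le r\}$, outside an event of vanishing probability. Since $\|M\|\ge|\rho|$ and $r,\eta$ are arbitrary, the proof is complete.
\end{proof}

\section{The kinetic limit: Proof of Theorem \ref{thm: kinetic}}\label{sec: proof}

It suffices to show that every sequence $\e\to0$ has a subsequence along which the conclusions hold almost surely. By Propositions \ref{prop: initial} and \ref{prop: key} and Fubini's theorem, we may choose the subsequence so that, almost surely, the limit in \textbf{(H3)} holds for all $x$ and
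\begin{equation}\label{good}
\e\log\kappa\to0,\qquad\e\log\big(\sup_x\|M(x,t;\cdot)\|/|\rho|\big)\to0\quad(t\in\mathbb Q)
\end{equation}
locally in measure on $\C_+$. We fix such a realization of $\xi$. From now on the argument is deterministic.

\subsection{Identification of the limit}\label{sec: identification}

For later use, we work on an open set $\Omega\subset\C_+$ of full measure on which $\gamma$ is locally bounded below by positive constants. Under \textbf{(H4)} we take $\Omega=\C_+$.

By Lemma \ref{lem: apriori} $(i)$, the subharmonic functions $u_\e(p,p';\cdot)$ are locally bounded, and they are equicontinuous in $(p,p')$. Consider any further subsequence along which $u_\e(p,p')\to u(p,p')$ in $L^1_{\loc}$ for all $p,p'$. By \eqref{good}, $\gamma_\e\to\gamma$ in measure. Hence $|\rho|\ge2$ outside sets of vanishing measure, and Lemma \ref{lem: floquet} shows that, for points with rational times,
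\begin{equation}\label{limit}
|h_\e(p)-h_\e(p')|\to u(p,p')\quad\text{locally in measure.}
\end{equation}

Let $K\subset\Omega$ be compact, and take $p'=(-n,0)$ with a large integer $n$. Then $h_\e(p')=-n\gamma_\e$, while $h_\e(p)$ is bounded on $K$ by Lemma \ref{lem: apriori} $(iii)$. So the modulus in \eqref{limit} can be removed outside a set of vanishing measure, and
$$h_\e(p)\to h(p):=u\big(p,(-n,0)\big)-n\gamma\quad\text{in measure on }K .$$
This formula defines $h(p)\in H^1_{\loc}\cap L^\infty_{\loc}(\Omega)$ for every $p$. By \eqref{limit} and equicontinuity,
$$u(p,p')=|h(p)-h(p')|\quad\text{for all }p,p' .$$
This proves \eqref{K1}. Lemma \ref{lem: apriori} $(iii)$ gives \eqref{K2}, and clearly $h(x+1,t)=h(x,t)+\gamma$.

For $0\le x\le1$, the bounds \eqref{kappa} and \eqref{good} give $|h(x,0)|+|\gamma-h(x,0)|=\gamma$. So $h(x,0)\ge0$, and therefore $h(x,0)=u((0,0),(x,0))=h_0(x)$.

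Under \textbf{(H4)}, $h$ is thus a kinetic solution. By Corollary \ref{cor: unique}, it does not depend on the further subsequence and is non-decreasing in $x$. This proves existence, uniqueness and part $(i)$.

\subsection{Convergence of the density}\label{sec: density}

Let $t_\e\to t$ and $I=[x,x']$. Put $m_\e^I=\int_I|q(\cdot,t_\e)|^2$. Let $2\pi\mu_\e^I$ be the Laplacian of $u_\e((x,t_\e),(x',t_\e);\cdot)$ in $\C_+$. By part $(i)$, $\mu_\e^I\to\mu_t^I$ vaguely.

The function $y|I|-u_\e$ is non-negative and superharmonic, so it dominates its Green potential $\int G(\cdot,\zeta)d\mu_\e^I$. We have $yG(iy,\zeta)\to2\im\zeta$ as $y\to\infty$. Hence Fatou's lemma and Lemma \ref{lem: apriori} $(iv)$ give $4\int\im\zeta\,d\mu_\e^I\le m_\e^I$. Letting $\e\to0$,
\begin{equation}\label{lower}
4\int\im\zeta\,d\mu_t^I\le\liminf_{\e\to0}m_\e^I .
\end{equation}

Next let $2\pi\mu=\Delta\gamma$. By Lemma \ref{lem: apriori} $(ii)$, $0\le y-\gamma\le\min(y,R^2/y)$, so $y-\gamma$ equals the Green potential of $\mu$. Moreover, $\mu$ is supported in $\{\im\zeta\le R\}$, where $G(iy,\zeta)\le2y\im\zeta/(y-R)^2$ for $y>R$. For $y>R$ the harmonic functions $\gamma_\e$ converge pointwise. Thus Lemma \ref{lem: apriori} $(iv)$ yields
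\begin{equation}\label{upper}
\limsup_{\e\to0}\|q_0\|_{L^2}^2\le\liminf_{y\to\infty}2y\big(y-\gamma(iy)\big)\le4\int\im\zeta\,d\mu .
\end{equation}

Let $I'=[x',x+1]$. Then $\mu_t^I+\mu_t^{I'}=\mu$ and, by mass conservation, $m_\e^I+m_\e^{I'}=\|q_0\|_{L^2}^2$. Comparing \eqref{lower} for $I$ and $I'$ with \eqref{upper}, we find $m_\e^I\to4\int\im\zeta\,d\mu_t^I$. This holds for every convergent sequence of times, so the convergence is uniform on $[-T,T]$. This proves part $(ii)$. \qed

\section{WKB data: Proof of Theorem \ref{thm: WKB} and Corollary \ref{cor: 3D}}\label{sec: WKB}

\subsection{The initial profile}\label{sec: profile}

Conjugation by the unitary matrix $e^{iS\sigma_3/2\e}$ turns $U$ at $t=0$ into a matrix that converges uniformly to
$$-i\big(z+\tfrac12S'\big)\sigma_3+\begin{pmatrix}0&\varphi_*\\-\bar\varphi_*&0\end{pmatrix}.$$
The eigenvalues of this matrix have real parts $\pm\gamma(s,z)$, where $\gamma(s,z)$ is the integrand in \eqref{h0}. It vanishes exactly when $\re z=-\frac12S'(s)$ and $y\le|\varphi_*(s)|$.

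On a compact interval $J$ where $\gamma(\cdot,z)>0$, a $C^1$ change of basis makes the system diagonal up to a uniformly small error. A narrow cone around the growing direction is then invariant, and $\e\log\|T_J\|\to\int_J\gamma(s,z)ds$. If $\gamma(\cdot,z)>0$ on all of $\T$, the same argument gives $\gamma_\e\to\int_0^1\gamma(s,\cdot)ds$ uniformly near $z$.

For all but countably many values of $\re z$, the zero set of $\gamma(\cdot,z)$ is closed and has measure zero. Cover it by finitely many intervals of small total length. On each of them, $0\le\e\log\|T_J\|\le y|J|$. By \eqref{kappa} and Proposition \ref{prop: initial}, the contributions of all the intervals add up in the limit. This proves \textbf{(H3)} with \eqref{h0}.

If $S$ is not constant, then neither is $S'$. The continuous function $\gamma=h_0(1,\cdot)$ is then positive on $\C_+$, and part $(i)$ follows.

From now on $S=0$. Then $\gamma$ vanishes exactly on the possibly empty segment
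$$Z=\{iy:0<y\le\min|\varphi_*|\}.$$
We must show that the limit $u$ also vanishes there. Put $\mathsf D(z)=\frac14\tau^2-1=-\det A$.

\subsection{Opening of spectral gaps}

\begin{lemma}\label{lem: gaps}
Let $K\subset\operatorname{int}K'$ and $K'\subset\C_+$ be compact. Let $r,\eta>0$, $y_*>\max_{K'}\im z$ and $\Lambda=e^{\eta/\e}$. Let $\mathcal E$ be the event on which $\|\xi\|_{H^3}\le r$, $|q_0(0)|\ge y_*$ and $\sup_{K'}\|M(0,0;\cdot)\|\le\Lambda$. Then
$$\PP\Big(\mathcal E\cap\big\{\inf_K\,(|\mathsf D|+|\mathsf D'|)\le\Lambda^{-400}\big\}\Big)\to0 .$$
\end{lemma}

\begin{proof}
Write $M=M(0,0)$, and perturb $q_0$ in the direction $\beta(x/\e)$, where $\beta\in C_c^\infty((0,1);\C)$. On $\mathcal E$, the second derivative of $M$ is $O(\Lambda)$. The first derivative is $M\Theta_\beta$, where
$$\Theta_\beta=\int_0^1T_{0,\e s}^{-1}\begin{pmatrix}0&\beta(s)\\-\bar\beta(s)&0\end{pmatrix}T_{0,\e s}\,ds .$$
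Up to a uniform error $o(1)$, we may compute $\Theta_\beta$ with the constant potential $q=q_0(0)$.

For this potential, suppose that a traceless matrix $A_0$ satisfies $\re\tr(A_0\Theta_\beta)=0$ for all $\beta$. Then the entries of $T_{0,\e s}A_0T_{0,\e s}^{-1}$ satisfy $c\equiv\bar b$. The equations for $b_x$ and $c_x$ give $yb=iq\im a$. Hence $a_x=0$ and $b_x=0$, so $(a,b)$ is a real multiple of $(z,iq)$. Since $|q|>y$, such an $A_0$ is nilpotent only if it vanishes. Consequently:
\begin{itemize}
\item the matrices $\Theta_\beta$ span a real space of dimension at least $5$;
\item for each nilpotent $A_0\neq0$, the numbers $\tr(A_0\Theta_\beta)$ span $\C$ over $\R$.
\end{itemize}
By compactness, both properties hold, with uniform constants, for one finite family of functions $\beta$.

Fix $z\in K$. If $\|A\|\le\delta\ll1$, then $M=\pm1+O(\delta)$, so the derivatives of $A$ are $\pm\Theta_\beta+O(\delta)$. We apply Lemma \ref{lem: ball} with $k=3$ to the finitely many choices of three directions and three real coordinates of $A$. This gives
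$$\PP(\mathcal E\cap\{\|A(z)\|\le\delta\})\lesssim(\Lambda^3\delta)^{9/4}.$$
By Cauchy's estimates, $A$ has Lipschitz constant $O(\Lambda)$ on $K$. Take $\delta=2\Lambda^{-40}$ and a net of mesh $c\delta/\Lambda$. Since $\Lambda^2\delta^{-2}(\Lambda^3\delta)^{9/4}\to0$, we may assume that $\|A\|\ge\Lambda^{-40}$ on $K$.

If, in addition, $|\tau(z)\mp2|\le\delta\le\Lambda^{-81}$, then $A/\|A\|$ is within $o(1)$ of a nilpotent matrix. The derivatives of $\tau$ are $\tr(A\Theta_\beta)$. By Lemma \ref{lem: ball} with $k=2$, this event has probability $O((\Lambda^{123}\delta)^{3/2})$.

Finally, suppose that $|\mathsf D|+|\mathsf D'|\le\delta_1=\Lambda^{-400}$ at some point of $K$. Then $|\tau\mp2|\lesssim\Lambda\delta_1$ within distance $\delta_1^{1/2}$ of that point. A net of mesh $\delta_1^{1/2}$ bounds the probability by $C\delta_1^{-1}(\Lambda^{124}\delta_1)^{3/2}\to0$.
\end{proof}

\begin{lemma}[The transfer matrix near a simple branch point]\label{lem: pin}
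Let $\Lambda=e^{\eta/\e}$ with $0<\eta\le1$, and fix $p$. Suppose that $\mathsf D(\lambda)=0$ and $|\mathsf D'(\lambda)|\ge\Lambda^{-401}$, and that $\|M(0)\|,\|M(p)\|\le\Lambda$ for $|z-\lambda|\le\Lambda^{-1}$. Then, for an absolute constant $C_1$ and small $\e$,
$$\|T(0,p;z)\|\le\Lambda^{C_1}\quad\text{for }|z-\lambda|\le\Lambda^{-C_1}.$$
\end{lemma}

\begin{proof}
Put $T=T(0,p)$, $A_0=A(0)$ and $A_1=A(p)$. Then $TA_0=A_1T$ and $A_j^2=\mathsf D$. Since $\mathsf D'=\tr(A_jA_j')$, the nilpotent matrices $A_j(\lambda)$ have norm at least $\Lambda^{-C}$. So there are a unit row vector $e$ and a unit column vector $v$ such that
$$E_1=\begin{pmatrix}e\\eA_1\end{pmatrix},\qquad E_0=(v,\ A_0v)$$
have determinants of modulus at least $\Lambda^{-C}$ on a disc of radius $\Lambda^{-C}$ around $\lambda$. We may assume that $\mathsf D$ has no other zero in this disc. With $F_0=eTv$ and $F_1=eTA_0v$,
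$$E_1TE_0=\begin{pmatrix}F_0&F_1\\F_1&\mathsf DF_0\end{pmatrix},\qquad F_1^2-\mathsf DF_0^2=-\det E_1\det E_0 .$$
Thus $F=F_1+\sqrt{\mathsf D}\,F_0$ is a holomorphic function of $\sqrt{z-\lambda}$ without zeros, and $|\log|F||\le C\log\Lambda$ at the center. By Lemma \ref{lem: apriori} $(i)$, $\log|F|\lesssim\e^{-1}$ everywhere. Harnack's inequality gives $|F|\le\Lambda^C$ on a disc whose radius is smaller by a factor $\e^2$. This bounds $F_1$ and $\sqrt{\mathsf D}F_0$ there. By the maximum principle it also bounds $F_0$, and hence $T$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: WKB} $(ii)$}

We follow Section \ref{sec: identification} with $\Omega=\C_+\setminus Z$. By the Borel--Cantelli lemma, we may also assume that the events in Lemma \ref{lem: gaps} eventually fail, for all rational parameters and rational rectangles $K,K'$. We claim that, for $p$ with rational time,
\begin{equation}\label{pinned}
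u(0,p;z)\to0\quad\text{as }z\to iy_0,\qquad0<y_0<\min|\varphi_*| .
\end{equation}

Choose $d$ with $[y_0-2d,y_0+2d]\subset(0,\min|\varphi_*|)$. For $0<\ell<d$, let $\mathcal R=\{|\re z|\le\ell,\ |y-y_0|\le d\}$. Let $C_0$ bound $u_\e(0,p)$ on all these rectangles. Fix a small $\eta>0$ and put $\Lambda=e^{\eta/\e}$. By \eqref{good}, $\e\log\|M(0)\|$ and $\e\log\|M(p)\|$ converge to the continuous function $\gamma$. By Hartogs' lemma, $\|M(0)\|,\|M(p)\|\le\Lambda$ on a thin rectangular neighborhood of $\mathcal R\cap i\R$.

By Section \ref{sec: profile}, $\e\log|\mathsf D|\to2\gamma>0$ locally uniformly off the imaginary axis. So the set $\Sigma=\{z\in\mathcal R:|\mathsf D|\le\Lambda^{-C_2}\}$ shrinks to that axis. Take $C_2$ to be a large absolute constant. By Lemma \ref{lem: gaps} and Rouch\'e's theorem, every point of $\Sigma$ is within $\Lambda^{-C_1}$ of a zero $\lambda$ as in Lemma \ref{lem: pin}. Therefore $u_\e(0,p)\le C_1\eta$ on $\Sigma$.

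On $\mathcal R\setminus\Sigma$, the function $\e\log|\mathsf D|+C_2\eta$ is harmonic and non-negative. On the vertical sides it is bounded below by a positive constant depending on $\ell$. The harmonic function
$$H(z)=2C_0\cos\Big(\frac{\pi\re z}{3\ell}\Big)\frac{\cosh(\pi(y-y_0)/3\ell)}{\cosh(\pi d/3\ell)}$$
is positive on $\mathcal R$, and it is at least $C_0$ on the horizontal sides. By the maximum principle,
$$u_\e(0,p)\le C_1\eta+C_\ell\big(\e\log|\mathsf D|+C_2\eta\big)+H\quad\text{on }\mathcal R\setminus\Sigma .$$
Letting $\e\to0$ and then $\eta\to0$, we get $u(0,p)\le2C_\ell\gamma+H$ inside $\mathcal R$. Since $\gamma(iy_0)=0$, and $H(iy_0)\to0$ as $\ell\to0$, this proves \eqref{pinned}.

Now put $\tilde h=h_0+4ty\re z$. For $x>x'$, the function $w=h_0(x)-h_0(x')$ is continuous, non-negative and subharmonic, and it is harmonic off the imaginary axis. For any $k\in\R$, the function $|w+ky\re z|$ is subharmonic. Off the axis, it is the modulus of a harmonic function. Near a point of the axis where $w>0$, it equals $w+ky\re z$. At the remaining points it vanishes. Thus $\tilde h$ satisfies \eqref{K1}. It also satisfies \eqref{K2}, because $0\le y-\gamma(s,z)\lesssim y/(1+|z|^2)$.

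By Lemma \ref{lem: comparison}, $|h(p)-\tilde h(p)|$ is subharmonic in $\Omega$. It is at most $C\min(y,1)$. Since $|h(p)|=u(0,p)$, it tends to zero at all points of $Z$ except possibly the tip, by \eqref{pinned}. The maximum principle gives $h(p)=\tilde h(p)$ for rational times, and then for all times by equicontinuity.

Section \ref{sec: density} now applies without change. Finally, $\mu_t^I$ does not depend on $t$, so the limit of $\int_I|q|^2$ equals its value $\int_I|\varphi_*|^2$ at $t=0$. \qed

\subsection{Proof of Corollary \ref{cor: 3D}}

Fix $\e$ and $\xi$. The initial data have fixed mass and bounded renormalized energy, and they satisfy hypothesis (H3) of \cite{HJ}. By \cite[Theorem 1.4 and Remark 1.5]{HJ}, the solution $\Psi$ is global for large $\omega$, and there are functions $v_\omega(t,\vartheta)$ with two properties.
\begin{itemize}
\item Up to a phase depending only on $t$, the difference between $\Psi$ and the product of $v_\omega$ with the transverse Gaussian tends to zero in $L^2(\R^3)$, uniformly in $t\ge0$.
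\item $v_\omega$ converges weak-$*$ in $L^\infty_tH^1_\vartheta$ on bounded time intervals to the solution $w$ of \eqref{1D}.
\end{itemize}
The first property and mass conservation give convergence of the $L^2$ norms. So $v_\omega\to w$ strongly in $L^2_{t,\vartheta}$. Since $\int_{2\pi I}|w|^2d\vartheta=2\e^{-2}\int_I|q|^2dx$, the inner limit equals $\int_0^T\big|\int_I|q|^2dx-4\int\im\zeta\,d\mu_t^I\big|dt$. It tends to zero in probability by Theorem \ref{thm: kinetic} or \ref{thm: WKB}. \qed

\appendix

\section{Classical solutions of the kinetic equation}\label{sec: classical}

Write $Gf(z)=\int_{\C_+}G(z,\zeta)f(\zeta)d\zeta$, so that $\Delta Gf=-2\pi f$.

\begin{proposition}
Let $(f,v)$ be a smooth solution of \eqref{kinetic} that is $1$-periodic in $x$. Assume that $f\ge0$ is supported in a fixed compact subset of $\C_+$, and that $y-Gf>0$. Then
$$\partial_xh=y-Gf,\qquad\partial_th=4y\re z+G(vf),\qquad h(0,0,\cdot)=0$$
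defines a kinetic solution, with $f=\frac1{2\pi}\Delta_z\partial_xh$ and $v=-\partial_th/\partial_xh$.
\end{proposition}

\begin{proof}
The first equation in \eqref{kinetic} says that the two formulas are compatible. The second says that $\partial_th=-v\,\partial_xh$. Hence, for fixed $z$,
$$d(\Delta_zh)=2\pi f\,(dx-v\,dt)=\frac{2\pi f}{\partial_xh}\,dh .$$
Since $\partial_xh$ is positive and periodic, $(h,t)$ are global coordinates on $\R^2$. So $\Delta_zh$ is a non-decreasing function of $h$ alone. Thus $w=h(p)-h(p')$ satisfies $w\Delta w\ge0$, which gives \eqref{K1}. The bound \eqref{K2} follows from $Gf+|G(vf)|\lesssim y/(1+|z|^2)$.
\end{proof}

By Corollary \ref{cor: unique}, such a classical solution describes the limit in Theorem \ref{thm: kinetic} whenever it has the initial profile $h_0$.

\end{document}
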